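\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title{Malleability and Bernoulli shifts with atomic base}
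\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37A15; Secondary 37A20, 46L55}
\keywords{Malleability, Bernoulli shifts, Markov random fields, cocycle superrigidity}

\begin{abstract}
We show that every Bernoulli shift of a countably infinite group is s-malleable in the sense of Popa, whatever its base probability space. This settles the case of a base with atoms, which Popa left open. The same conclusion holds if the base is any von Neumann algebra with nontrivial centre. It also holds for Markov random fields whose disagreement clusters are finite, and these are consequently cocycle superrigid when the group has property~(T). We moreover determine exactly which generalized Bernoulli shifts are malleable, and we exhibit a free weakly mixing action which is malleable but not s-malleable.
\end{abstract}


\maketitle

\section{Introduction}\label{S-intro}

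Much of what is known about the rigidity of measure-preserving actions and their crossed products comes from Popa's deformation/rigidity theory. Its basic principle is that a rigid object, such as a cocycle of a Kazhdan group, cannot change in any essential way along a continuous deformation. If the deformation carries the action to an independent copy of itself, then the object is forced to be of a very special form \cite{Pop06,Pop07,Pop08}. The existence of such a deformation is called malleability.

Let $\sigma$ be a state-preserving action of a countable group $G$ on a von Neumann algebra $(M,\varphi)$. We write $\cC(\sigma)$ for the group of automorphisms of $M\ovt M$ which preserve $\varphi\otimes\varphi$ and commute with every $\sigma_g\otimes\sigma_g$. A probability-measure-preserving action $G\curvearrowright(X,\mu)$ is identified with the action on $L^\infty(X,\mu)$, in which case $\cC(\sigma)$ is the centralizer of the diagonal action on $X\times X$.

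\begin{definition}[see Section 2 of \cite{Pop08}]\label{D-malleable}
The action $\sigma$ is \emph{malleable} if the connected component of the identity in $\cC(\sigma)$ contains an automorphism which maps $M\otimes 1$ onto $1\otimes M$. It is \emph{s-malleable} if there are a continuous one-parameter group $(\alpha_t)_{t\in\Rb}$ in $\cC(\sigma)$ and a $\beta\in\cC(\sigma)$ with $\beta^2=\id$ such that
\[
\alpha_1(M\otimes 1)=1\otimes M,\qquad
\beta(a\otimes 1)=a\otimes 1,\qquad
\beta\alpha_t\beta=\alpha_{-t}
\]
for all $a\in M$ and $t\in\Rb$.
\end{definition}

Malleability is also commonly defined using a path or a one-parameter group, and these variants lie between the two conditions above. The reflection $\beta$ is what allows one, in Popa's arguments, to pass from small values of $t$ to $t=1$.

The original example is the Bernoulli shift $G\curvearrowright(X_0,\mu_0)^G$ with an atomless base. Here one may take $\mu_0$ to be the Gaussian measure on $\Rb$ and let $\alpha_t$ and $\beta$ act by a rotation and a reflection of $\Rb^2$ at each site. Gaussian actions are s-malleable for the same reason \cite{Fur07}. Nothing of this kind is available for the shift on $\{0,1\}^G$, since a four-point space has only finitely many automorphisms.

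Popa notes in Section 4 of \cite{Pop06} that he could prove malleability of commutative Bernoulli shifts only for atomless bases, and in Section 3 of Vaes's Bourbaki report \cite{Vae07} the actions with atomic base are described as no longer being malleable. Two substitutes have been used instead. Popa embedded these shifts into malleable noncommutative ones, which led to the notions of sub malleability and sub s-malleability \cite{Pop06}. Ioana enlarged the base by a free product, and obtained a weak malleability that holds for every tracial base algebra \cite{Ioa07}. Both suffice for many rigidity theorems, but both take place outside of $X\times X$. To our knowledge the question of whether the shifts themselves are malleable has remained unresolved.

We prove here that every Bernoulli shift of a countably infinite group is s-malleable (Theorem~\ref{T-bernoulli}). The flow can be taken to have period four, so that the orthogonal group $\mathrm{O}(2)$ acts on a pair of independent fields of coin tosses just as it does on a pair of Gaussian fields. The proof uses only a nontrivial central projection in the base, and so it applies to every base algebra which is not a factor, however rigid that algebra may be. With a separate argument for matrix algebras, it covers all injective tracial bases (Theorem~\ref{T-injective}).

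Independence of the coordinates is not essential. We obtain s-malleability for every positive Markov random field for which two independent samples disagree only on finite clusters (Theorem~\ref{T-markov}). Popa's cocycle superrigidity theorem then applies, for instance, to the low temperature ordered phases of the Potts model on a Kazhdan group (Corollary~\ref{C-superrigid} and Remark~\ref{R-potts}).

For generalized Bernoulli shifts $G\curvearrowright(X_0,\mu_0)^I$, atoms can be a genuine obstruction. Such an action is malleable if and only if either $\mu_0$ has at most one atom or every stabilizer has infinitely many finite orbits in $I$ (Theorem~\ref{T-generalized}). Popa observed in Section 2 of \cite{Pop08} that all known malleable deformations come with a reflection. Using a base with exactly one atom, we give a free weakly mixing action which is malleable, even by a one-parameter group, but is not s-malleable (Corollary~\ref{C-separate}).

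Our strategy is to exchange the two copies at each site abruptly, at a time which is uniformly distributed in $[0,1]$ and is computed equivariantly from the configuration itself. An exchange of tensor factors through many small pieces was used for a different purpose by Kerr, Li, and Pichot \cite{KerLiPic10}. Organizing local changes by means of a factor which they leave untouched is the marker method of Keane and Smorodinsky \cite{KeaSmo79}, a form of which Seward employed over arbitrary groups \cite{Sew22}. These two ideas are enough to produce a path. For a one-parameter group, however, the exchange times cannot be left untouched: after running for time $t$, every one of them must have decreased by $t$ modulo one, and the reflection must reverse them. The main point of the paper is that this can be arranged by a parity rule which extracts square roots of a quarter turn indefinitely (Lemma~\ref{L-roots}). For $G=\Zb$, compact connected groups commuting with a Bernoulli shift of finite entropy are familiar from Rudolph's work on isometric extensions \cite{Rud78}. Our construction uses no Ornstein theory, and it applies equally to torsion groups and to nonamenable groups.

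Von Neumann algebras have separable predual, states are faithful and normal, and probability spaces are standard. We write $\|a\|_2=\varphi(a^*a)^{1/2}$ and give the group of state-preserving automorphisms the topology of pointwise $\|\cdot\|_2$-convergence. It is then a Polish group, and in particular complete for its two-sided uniformity. Throughout, $G$ is a countably infinite group.

\section{Square roots in products of dihedral groups}\label{S-roots}

This section contains the combinatorial part of the construction. Let
\[
K=\langle r,b\mid r^4=b^2=1,\ brb=r^{-1}\rangle
\]
be the dihedral group of order eight, and set $f=br$. Then $f^2=1$ and $r=bf$. Let $\chi,\psi\colon K\to\Zb/2\Zb$ be the homomorphisms determined by
\[
\chi(r)=1,\quad\chi(b)=0,\qquad\psi(r)=0,\quad\psi(b)=1.
\]

\begin{definition}\label{D-hierarchy}
A \emph{dyadic hierarchy} on a countable set $Q$ is a sequence $(\cP_n)_{n\geq0}$ of partitions of $Q$ such that $\cP_0$ consists of the singletons and each block $W\in\cP_{n+1}$ is the union of two blocks of $\cP_n$, one designated as its left half $W'$ and the other as its right half $W''$.
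\end{definition}

Each block is thus linearly ordered from left to right, and we write $\ell(W)$ for its first point. We do not require that any two points of $Q$ lie in a common block.

Fix a dyadic hierarchy on $Q$. Let $\bb\colon K^Q\to K^Q$ be left multiplication by $b$ in every coordinate. For a block $W$ and $k\in K^Q$ set
\[
c_W(k)=\psi(k_{\ell(W)})+\sum_{q\in W}\chi(k_q)\in\Zb/2\Zb .
\]
The value of $c_W$ changes whenever a single coordinate in $W$ is multiplied by $r^{\pm1}$, and it also changes when $\bb$ is applied.

We define maps $R_W\colon K^Q\to K^Q$ recursively. If $W=\{q\}$ then $R_W$ multiplies the coordinate at $q$ on the left by $r$. Otherwise
\[
R_W(k)=
\begin{cases}
R_{W'}(k)&\text{if } c_W(k)=0,\\
R_{W''}(k)&\text{if } c_W(k)=1.
\end{cases}
\]
Thus $R_W$ multiplies exactly one coordinate by $r$. This coordinate lies in $W$ and is determined by the restriction of $k$ to $W$.

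\begin{lemma}\label{L-roots}
Let $W\in\cP_n$. Then:
\begin{enumerate}
\item $R_W$ is a bijection, and $R_W^2=R_{W'}R_{W''}$ if $n\geq1$;
\item in $2^n$ successive applications of $R_W$, each coordinate in $W$ is multiplied by $r$ exactly once;
\item $\bb R_W\bb=R_W^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three assertions are clear for $n=0$, and we proceed by induction. Every application of $R_W$ changes $c_W$, and so successive applications alternate between $R_{W'}$ and $R_{W''}$. These two maps commute, since they read and modify disjoint sets of coordinates. Hence $R_W^2=R_{W'}R_{W''}$, and in particular $R_W$ is a bijection. Moreover, $2^n$ successive applications of $R_W$ consist of $2^{n-1}$ successive applications of each of $R_{W'}$ and $R_{W''}$, which gives (2).

For (3), suppose that $c_W(k)=0$. Then $c_W(\bb k)=1$, so that
\[
\bb R_W\bb k=\bb R_{W''}\bb k=R_{W''}^{-1}k .
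\]
On the other hand $c_W(R_{W''}^{-1}k)=1$, and therefore $R_W(R_{W''}^{-1}k)=k$. Thus $\bb R_W\bb k=R_W^{-1}k$. When $c_W(k)=1$ the same argument applies with $W'$ in place of $W''$.
\end{proof}

Let $R_n\colon K^Q\to K^Q$ apply $R_W$ simultaneously on all blocks $W\in\cP_n$. By Lemma~\ref{L-roots} we have $R_{n+1}^2=R_n$, and so we may define
\[
R^t=(R_n)^j\qquad\text{for } t=j2^{-n}\in\Zb[1/2].
\]
These maps are canonical: a bijection between two sets with dyadic hierarchies which respects the hierarchies intertwines them.

\begin{lemma}\label{L-dyadic}
The maps $R^t$ form an action of $\Zb[1/2]$ on $K^Q$ which preserves Haar measure. The map $R^1$ is left multiplication by $r$ in every coordinate, and $\bb R^t\bb=R^{-t}$ for all $t$. For $q\in Q$ and dyadic $t\in[0,1]$, the set $\{k:(R^tk)_q\neq k_q\}$ has Haar measure $t$.
\end{lemma}

\begin{proof}
The map $R_n$ is a product of permutations of the finite sets $K^W$ for $W\in\cP_n$, and so it preserves Haar measure. In view of Lemma~\ref{L-roots}, only the last assertion remains. Let $E$ be the set of $k$ for which $R_n$ changes the coordinate at $q$. By Lemma~\ref{L-roots}(2) the sets $R_n^{-i}E$ for $0\leq i<2^n$ partition $K^Q$, and so each has measure $2^{-n}$. When $t=j2^{-n}$, the set in question is the union of the first $j$ of them.
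\end{proof}

\section{Frames and controlled permutations}\label{S-frames}

We next formulate a condition under which the maps $R^t$ can be run inside a pair of configurations on $G$. The outcome is Lemma~\ref{L-frame}, which will be applied in Sections~\ref{S-bernoulli} and~\ref{S-markov}. We begin with two standard ways of making equivariant choices.

\begin{notation}\label{N-retraction}
Fix an enumeration $h_0=1,h_1,h_2,\ldots$ of $G$. For a nonempty set $L\subseteq G$ define $p_L\colon G\to L$ by $p_L(g)=gh_j$, where $j$ is least such that $gh_j\in L$.
\end{notation}

The map $p_L$ fixes the points of $L$, and $p_{gL}(gh)=gp_L(h)$. If $L$ is a random nonempty set whose distribution is invariant under left translation, then
\[
\sum_{g\in G}\operatorname{Prob}(p_L(g)=1)=\sum_{g\in G}\operatorname{Prob}(p_L(1)=g^{-1})=1,
\]
and so almost surely all fibres of $p_L$ are finite. In particular $L$ is almost surely infinite.

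\begin{lemma}\label{L-selection}
Let $G\curvearrowright(Y,\nu)$ be an essentially free probability-measure-preserving action, and let $\eta\mapsto L(\eta)$ be an equivariant measurable assignment of infinite subsets of $G$ to points of $Y$. Then one can assign to almost every $\eta$, equivariantly and measurably, a linear order on $G$ and a dyadic hierarchy on $L(\eta)$.
\end{lemma}

\begin{proof}
We may assume that the action is free and Borel. The map $g\mapsto g^{-1}\eta$ identifies $G$ with the orbit of $\eta$, and $L(\eta)$ with the intersection of this orbit with $Y_0=\{\zeta\in Y:1\in L(\zeta)\}$. Any Borel structure on the orbits pulls back to an equivariant assignment. In particular a Borel linear order on $Y$ yields the required order on $G$.

By Proposition 7.4 of \cite{KecMil04}, a countable Borel equivalence relation whose classes are all infinite has a Borel subrelation whose classes all have two elements. Apply this to the orbit relation restricted to $Y_0$, and declare the smaller point of each pair to be the left one. This gives $\cP_1$. The set of left points again meets each orbit in an infinite set, and pairing these points gives $\cP_2$. We continue in this way.
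\end{proof}

Note that $\cP_2$ is a partition of $L(\eta)$ into ordered quadruples.

\begin{notation}\label{N-omega}
Set $S=G\times\{0,1\}$, with $G$ acting by left translation on the first coordinate. We refer to $G\times\{0\}$ and $G\times\{1\}$ as the two \emph{rows}. Let $\Sigma$ be a finite set containing two distinct symbols $0$ and $1$, and set $\Omega=\Sigma^S$. A permutation $\pi$ of $S$ acts on $\Omega$ by $(\pi\omega)(\pi s)=\omega(s)$. We let $\Pb$ be a $G$-invariant probability measure on $\Omega$.
\end{notation}

Let $(g_1,g_2,g_3,g_4)$ be a quadruple of distinct elements of $G$. We say that it is \emph{active} for $\omega\in\Omega$ if the restriction of $\omega$ to the eight points above it is one of the patterns
\[
\begin{pmatrix}e_i\\ e_j\end{pmatrix}
\quad\text{or}\quad
\begin{pmatrix}e_j\\ e_i\end{pmatrix},
\qquad i\in\{1,2\},\ j\in\{3,4\},
\]
where $e_1=1000$, $e_2=0100$, $e_3=0010$, and $e_4=0001$. No column of an active pattern has both entries equal to $1$.

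If $C\subseteq G$ contains the quadruple, then $K$ acts on $C\times\{0,1\}$ as follows. The element $f$ exchanges the two rows. The element $b$ exchanges $(g_1,1)$ with $(g_2,1)$ and $(g_3,1)$ with $(g_4,1)$, and fixes every other point. This does define an action, because $b$ and $fbf$ are commuting involutions. These two involutions change the two rows of an active pattern independently, and $f$ exchanges the rows, so that $K$ permutes the eight active patterns simply transitively.

\begin{definition}\label{D-frame}
A \emph{frame} for $\Pb$ consists of a factor map $\xi$ from $(\Omega,\Pb)$ onto an essentially free action $G\curvearrowright(Y,\nu)$, together with an equivariant measurable assignment to each $\eta\in Y$ of a partition of $G$ into finite \emph{pieces}, infinitely many of which are ordered quadruples designated as \emph{clocks}. A \emph{move} at $\omega$ consists either in exchanging the rows above one piece of $\xi(\omega)$ or in applying $b$ at one clock of $\xi(\omega)$. We require the following, on a conull set which is closed under moves:
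\begin{enumerate}
\item every clock of $\xi(\omega)$ is active for $\omega$;
\item moves do not change the value of $\xi$;
\item the countable equivalence relation generated by the moves preserves $\Pb$.
\end{enumerate}
\end{definition}

\begin{definition}\label{D-controlled}
A \emph{controlled permutation} is a measurable map $\pi$ from $\Omega$ to the permutations of $S$, taken modulo null sets, such that $T_\pi\colon\omega\mapsto\pi(\omega)\omega$ is an invertible measure-preserving transformation of $(\Omega,\Pb)$. It is \emph{equivariant} if $\pi(g\omega)=g\pi(\omega)g^{-1}$ for all $g\in G$ and almost all $\omega$.
\end{definition}

The controlled permutations form a group under the product
\[
(\pi'\pi)(\omega)=\pi'(T_\pi\omega)\pi(\omega).
\]

\begin{lemma}\label{L-frame}
Suppose that $\Pb$ admits a frame. Then there are equivariant controlled permutations $\iota$ and $\pi_t$ for $t\in\Zb[1/2]$ such that:
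\begin{enumerate}
\item $\pi_s\pi_t=\pi_{s+t}$, $\iota\pi_t\iota=\pi_{-t}$, and $\pi_4=\iota^2=1$;
\item almost surely $\iota(\omega)(g,0)=(g,0)$ and $\pi_1(\omega)(g,1)=(g,0)$ for all $g\in G$;
\item for $g\in G$ and dyadic $t\in[0,1]$, the probability that $\pi_t(\omega)$ fixes both $(g,0)$ and $(g,1)$ is $1-t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\eta\in Y$ let $Q=Q(\eta)$ be the set of first points of the clocks. Lemma~\ref{L-selection} gives a dyadic hierarchy on $Q$ and a linear order on $G$. Represent each clock by its first point and every other piece by its least point. For $q\in Q$ let $C_q$ be the union of the pieces whose representative is sent to $q$ by $p_Q$. For almost every $\eta$ the sets $C_q$ are finite and partition $G$, and $C_q$ contains exactly one clock, namely the one beginning at $q$.

Letting one copy of $K$ act on each $C_q\times\{0,1\}$, we realize the compact group $K^Q$ as a group of permutations of $S$. Its action on $\Omega$ is continuous, and each element of $\bigoplus_QK$ acts on the fibre $\xi^{-1}(\eta)$ by a finite sequence of moves.

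Disintegrate $\Pb=\int\Pb_\eta\,d\nu(\eta)$ over $\xi$. The equivalence relation in Definition~\ref{D-frame}(3) is generated by a countable group of Borel automorphisms, each of which preserves $\Pb$ and $\xi$. By the uniqueness of disintegration, this relation preserves $\Pb_\eta$ for almost every $\eta$. Hence $\Pb_\eta$ is invariant under $\bigoplus_QK$, and by continuity under all of $K^Q$.

Let $\Omega_\eta$ be the set of configurations for which every clock of $\eta$ is active. It is $K^Q$-invariant and has full $\Pb_\eta$-measure. Fix once and for all one of the eight active patterns. For $\omega\in\Omega_\eta$ define $\kappa(\omega)\in K^Q$ by letting $\kappa(\omega)_q$ be the element which carries this pattern to the one that $\omega$ displays on the clock in $C_q$. Then $\kappa(k\omega)=k\kappa(\omega)$ for all $k\in K^Q$. Consequently
\[
\omega\mapsto\big(\kappa(\omega),\,\kappa(\omega)^{-1}\omega\big)
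\]
identifies $\Omega_\eta$ with $K^Q\times\kappa^{-1}(1)$, with $K^Q$ acting by left translation on the first factor. Being invariant, $\Pb_\eta$ is the product of Haar measure with a measure on the second factor.

With $\eta=\xi(\omega)$ we now set
\[
\pi_t(\omega)=R^t(\kappa(\omega))\,\kappa(\omega)^{-1}\in K^Q,
\qquad
\iota(\omega)=(b)_{q\in Q}\in K^Q .
\]
In the above coordinates $T_{\pi_t}=R^t\times\id$ and $T_\iota=\bb\times\id$. These are invertible and preserve $\Pb_\eta$ for almost every $\eta$. They therefore preserve $\Pb$ and almost surely preserve $\xi$. So $\pi_t$ and $\iota$ are controlled permutations, and they are equivariant because all of our choices were.

Since $\xi$ is preserved, writing $k=\kappa(\omega)$ we have
\begin{align*}
(\pi_s\pi_t)(\omega)&=(R^sR^tk)(R^tk)^{-1}(R^tk)k^{-1}=\pi_{s+t}(\omega),\\
(\iota\pi_t\iota)(\omega)&=(\bb R^t\bb k)k^{-1}=\pi_{-t}(\omega).
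\end{align*}
Also $\pi_1(\omega)=(r)_{q\in Q}$, and (1) follows. As $b$ fixes the row $G\times\{0\}$ pointwise and $r=bf$, we obtain (2). Finally, for $t\in[0,1]$ each coordinate of $\pi_t(\omega)$ is $1$ or $r$. Given $\eta$, the index $q$ with $g\in C_q$ is determined and $\kappa(\omega)$ is Haar distributed, and so (3) follows from Lemma~\ref{L-dyadic}.
\end{proof}

\section{Malleability of Bernoulli shifts}\label{S-bernoulli}

We now prove our main result, Theorem~\ref{T-bernoulli}. Let $(B,\varphi)$ be a von Neumann algebra with a state. The \emph{Bernoulli shift} with base $(B,\varphi)$ is the action $\sigma$ of $G$ on $M=(B,\varphi)^{\otimes G}$ by left translation of the tensor factors. We identify $N=M\ovt M$ with $(B,\varphi)^{\otimes S}$ and write $\Phi$ for its product state. For $a\in B$ and $s\in S$ we write $a^{(s)}$ for the copy of $a$ at position $s$.

For the rest of this section we assume that $B$ has a central projection $e\neq0,1$. The projections $e^{(s)}$ generate a central subalgebra of $N$. We identify it with $L^\infty(\Omega,\Pb)$, where $\Sigma=\{0,1\}$ and under $\Pb$ the coordinates are independent and equal to $1$ with probability $p=\varphi(e)$.

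\begin{lemma}\label{L-product frame}
The product measure $\Pb$ admits a frame.
\end{lemma}

\begin{proof}
Set
\[
D(\omega)=\{g\in G:\omega(g,0)=\omega(g,1)=1\}.
\]
The elements of $G$ belong to $D$ independently with probability $p^2\in(0,1)$. As $G$ is infinite, it acts essentially freely on the values of $D$, and $G\setminus D$ is almost surely infinite. By Lemma~\ref{L-selection} we can partition $G\setminus D$ into ordered quadruples in a way that depends equivariantly on $D$ alone.

The pieces will be these quadruples together with the singletons in $D$. The clocks will be those quadruples of the partition which are active. We let $\xi(\omega)$ record $D(\omega)$ and the set of clocks. This factor is essentially free because it factors onto $D$.

Conditionally on $D$, the columns above $G\setminus D$ are independent and identically distributed, and they take each of the three values other than $(1,1)$ with positive probability. So the quadruples are active independently with a fixed positive probability, and there are almost surely infinitely many clocks.

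Exchanging the rows above a piece changes neither $D$ nor the set of active quadruples. Applying $b$ at a clock replaces one active pattern by another, and this does not change $D$ because active patterns have no column $(1,1)$. Thus moves preserve $\xi$. Finally, the relation generated by the moves is contained in the orbit relation of the group of finitely supported permutations of $S$, which preserves $\Pb$.
\end{proof}

When $B=L^\infty(X_0,\mu_0)$, the next lemma says that one can rearrange the coordinates of a point of $X_0^S$ by the permutation $\pi(\omega)$, where $\omega$ is the image of the point in $\Omega$, without changing the product measure.

\begin{lemma}\label{L-lift}
For every controlled permutation $\pi$ there is a unique $\Phi$-preserving automorphism $\Theta_\pi$ of $N$ such that
\begin{equation}\label{E-lift}
\Theta_\pi(a^{(s)})=\sum_{u\in S}1_{\{\omega\,:\,\pi(\omega)u=s\}}\,a^{(u)}
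\end{equation}
for all $a\in B$ and $s\in S$. We have $\Theta_\pi\Theta_{\pi'}=\Theta_{\pi'\pi}$, and $\Theta_\pi\in\cC(\sigma)$ if $\pi$ is equivariant.
\end{lemma}

\begin{proof}
For fixed $s$ the indicator functions in \eqref{E-lift} are central projections with sum $1$, and so \eqref{E-lift} defines a unital $*$-homomorphism from $B$ to $N$. The homomorphisms for different $s$ have commuting ranges, because $\pi(\omega)^{-1}$ is injective. They thus combine to give a $*$-homomorphism $\Theta_\pi$ on the algebraic tensor product.

Set $\varphi_1(a)=\varphi(ea)/p$ and $\varphi_0(a)=\varphi((1-e)a)/(1-p)$. For distinct $u_1,\ldots,u_n\in S$ and $w\in L^\infty(\Omega)$ we have
\[
\Phi\Big(w\prod_{j}a_j^{(u_j)}\Big)=\int w(\omega)\prod_j\varphi_{\omega(u_j)}(a_j)\,d\Pb(\omega),
\]
as one checks on cylinder functions $w$. If $\pi(\omega)u=s$ then $\omega(u)=(T_\pi\omega)(s)$. Hence for distinct $s_1,\ldots,s_n\in S$,
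\[
\Phi\Big(\prod_j\Theta_\pi(a_j^{(s_j)})\Big)
=\int\prod_j\varphi_{(T_\pi\omega)(s_j)}(a_j)\,d\Pb(\omega)
=\prod_j\varphi(a_j),
\]
where the last step uses that $T_\pi$ preserves $\Pb$. So $\Theta_\pi$ preserves the faithful state $\Phi$, and therefore extends to a normal endomorphism of $N$.

Taking $a=e$ in \eqref{E-lift} shows that $\Theta_\pi(w)=w\circ T_\pi$ for $w\in L^\infty(\Omega)$. It follows that
\[
\Theta_\pi\Theta_{\pi'}(a^{(s)})
=\sum_{u,v\in S}1_{\{\omega\,:\,\pi'(T_\pi\omega)u=s,\ \pi(\omega)v=u\}}\,a^{(v)}
=\Theta_{\pi'\pi}(a^{(s)}).
\]
In particular $\Theta_\pi$ is invertible. The automorphism $\sigma_g\otimes\sigma_g$ is the one associated to the constant controlled permutation $g^{-1}$, and an equivariant $\pi$ commutes with this.
\end{proof}

\begin{theorem}\label{T-bernoulli}
Let $G$ be a countably infinite group and let $(B,\varphi)$ be a von Neumann algebra with a state. If $B$ is not a factor, then the Bernoulli shift with base $(B,\varphi)$ is s-malleable. Moreover, one can arrange that $\alpha_4=\id$ and $\alpha_1(a\otimes1)=1\otimes a$ for all $a\in M$.

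In particular $G\curvearrowright(X_0,\mu_0)^G$ is s-malleable for every probability space $(X_0,\mu_0)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{L-product frame} there are controlled permutations $\pi_t$ and $\iota$ as in Lemma~\ref{L-frame}. Set $\beta=\Theta_\iota$ and $\alpha_t=\Theta_{\pi_t}$ for $t\in\Zb[1/2]$. By Lemma~\ref{L-lift} these belong to $\cC(\sigma)$ and satisfy
\[
\alpha_s\alpha_t=\alpha_{s+t},\qquad\beta\alpha_t\beta=\alpha_{-t},\qquad\alpha_4=\beta^2=\id .
\]
Lemma~\ref{L-frame}(2) and \eqref{E-lift} give $\beta(a^{(g,0)})=a^{(g,0)}$ and $\alpha_1(a^{(g,0)})=a^{(g,1)}$ for $a\in B$. Hence $\beta$ fixes $M\otimes1$ pointwise, and $\alpha_1(a\otimes1)=1\otimes a$ for $a\in M$.

Let $F\subseteq G$ be finite, let $a$ belong to the algebraic tensor product over $F\times\{0,1\}$, and let $t\in[0,1]$ be dyadic. Let $z$ be the central projection given by the event that $\pi_t(\omega)$ fixes $F\times\{0,1\}$ pointwise. Then $z\alpha_t(a)=za$ by \eqref{E-lift}, while $\Phi(1-z)\leq|F|t$ by Lemma~\ref{L-frame}(3). Therefore
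\[
\|\alpha_{-t}(a)-a\|_2=\|\alpha_t(a)-a\|_2\leq2\|a\|\,(|F|t)^{1/2}.
\]
Such elements $a$ are $\|\cdot\|_2$-dense, and so the homomorphism $t\mapsto\alpha_t$ is continuous for the topology that $\Zb[1/2]$ inherits from $\Rb$. Since $\cC(\sigma)$ is complete for its two-sided uniformity, this homomorphism extends to a continuous homomorphism on $\Rb$. The relation $\beta\alpha_t\beta=\alpha_{-t}$ persists by continuity.

For the last statement take $B=L^\infty(X_0,\mu_0)$. This is a factor only when $\mu_0$ is a point mass, in which case there is nothing to prove.
\end{proof}

\section{Bernoulli shifts whose base is a factor}\label{S-factors}

Here we complete the picture for injective tracial bases. Popa treats Bernoulli shifts over matrix algebras and their tensor products in \cite{Pop06,Pop07}, in a framework in which the algebra being deformed need not be the tensor square. The following argument produces the flow and the reflection on the tensor square itself, as Definition~\ref{D-malleable} requires.

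\begin{lemma}\label{L-type I}
If $B$ is a type I factor and $\varphi$ is a state on $B$, then the Bernoulli shift with base $(B,\varphi)$ is s-malleable.
\end{lemma}

\begin{proof}
We may assume that $B=B(\cH)$ with $\dim\cH\geq2$. Choose a self-adjoint unitary $v\neq\pm1$ which commutes with the density operator of $\varphi$. On $\cH\otimes\cH$ let $F_0$ be the flip, and set $V=1\otimes v$ and $U=F_0V$. These unitaries lie in the centralizer of $\varphi\otimes\varphi$, and
\[
U(a\otimes1)U^*=1\otimes a,\qquad VUV=U^*,\qquad U^2=v\otimes v .
\]
So the spectrum $\Lambda$ of $U$ satisfies $\{i,-i\}\subseteq\Lambda\subseteq\{1,-1,i,-i\}$.

View $N$ as $(B\ovt B)^{\otimes G}$. The copies of $U$ generate a subalgebra $L^\infty(\Lambda^G)$ of the centralizer of $\Phi$, on which $\Phi$ is a product measure giving positive weight to every point of $\Lambda$. The involution $\beta=\Ad(V)^{\otimes G}\in\cC(\sigma)$ fixes $M\otimes1$ pointwise and acts on $\Lambda^G$ by complex conjugation.

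For $\lambda\in\Lambda^G$ set $L(\lambda)=\{g:\lambda_g=\pm i\}$, which is almost surely nonempty. Let $n_g(\lambda)$ be $0$, $1$, or $-1$ according as $\lambda_g$ is $1$, $i$, or $-i$. If $\lambda_g=-1$, set $n_g(\lambda)=2n_h(\lambda)$ where $h=p_{L(\lambda)}(g)$. These functions are equivariant, and
\begin{equation}\label{E-charges}
i^{n_g(\lambda)}=\lambda_g,\qquad n_g(\overline\lambda)=-n_g(\lambda).
\end{equation}
For finite $E\subseteq G$ and $t\in\Rb$ set $u_{E,t}=\exp\big(\frac{\pi it}{2}\sum_{g\in E}n_g\big)$.

Let $F\subseteq G$ be finite. If $\lambda$ and $\lambda'$ agree off $F$, then $n_g(\lambda)=n_g(\lambda')$ unless one of $g$, $p_{L(\lambda)}(g)$, and $p_{L(\lambda')}(g)$ lies in $F$. The fibres of these retractions are almost surely finite. Thus for $\zeta,\zeta'\in\Lambda^F$ the sum
\[
d_{\zeta,\zeta'}=\sum_{g\in G}\big(n_g(\zeta,\cdot)-n_g(\zeta',\cdot)\big)
\]
has only finitely many nonzero terms at almost every point of $\Lambda^{G\setminus F}$. Write $P_\zeta$ for the minimal projection of $L^\infty(\Lambda^F)$ corresponding to $\zeta$. If $a\in P_\zeta(B\ovt B)^{\otimes F}P_{\zeta'}$, then as $E$ increases to $G$ we get, by bounded convergence,
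\[
u_{E,t}\,a\,u_{E,t}^*\longrightarrow\exp\big(\tfrac{\pi it}{2}d_{\zeta,\zeta'}\big)\,a
\quad\text{in }\|\cdot\|_2 .
\]

Such elements $a$ span a dense subspace, and the same applies with $-t$ in place of $t$. So $\Ad(u_{E,t})$ converges to an automorphism $\alpha_t$. The $\alpha_t$ form a one-parameter group, which is continuous by the displayed formula. They commute with the shift, which sends $u_{E,t}$ to $u_{gE,t}$. Finally, \eqref{E-charges} gives $\alpha_1=\Ad(U)^{\otimes G}$ and $\beta\alpha_t\beta=\alpha_{-t}$.
\end{proof}

\begin{theorem}\label{T-injective}
The Bernoulli shift of a countably infinite group with any injective tracial base $(B,\tau)$ is s-malleable.
\end{theorem}

\begin{proof}
By Theorem~\ref{T-bernoulli} and Lemma~\ref{L-type I} we may assume that $B$ is a $\mathrm{II}_1$ factor. By \cite{Con76} it is then an infinite tensor product of copies of $M_2(\Cb)$. So the shift is a tensor product of shifts to which Lemma~\ref{L-type I} applies, and we take the tensor products of the corresponding flows and reflections.
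\end{proof}

\begin{remark}\label{R-rigid}
Some hypothesis on a factorial base is needed. Suppose that $B$ is a $\mathrm{II}_1$ factor with property (T) \cite{ConJon85}, equipped with its trace, and regard it as one of the tensor factors of $M\otimes1$. The automorphisms $\theta$ of $N$ which agree on $B$ with an inner automorphism form a subgroup $\cU$. It is open by Connes's argument in \cite{Con80}. Indeed, for $\theta$ near the identity, property (T) gives a nonzero partial isometry $v$ with $\theta(a)v=va$ for all $a\in B$. We can replace $v$ by a unitary because the relative commutants of $B$ and $\theta(B)$ are $\mathrm{II}_1$ factors.

Suppose that $\theta\in\cU$ is implemented on $B$ by $u$ and that $\theta(B)\subseteq1\otimes M$. For unitaries $w_n\in B$ tending weakly to zero, $\theta(w_n)uw_n^*$ tends weakly to zero, as one sees by approximating $u$ by sums of elementary tensors. But this sequence is constantly equal to $u$. Since $\cU$ contains the identity component of $\Aut(N)$, the shift with base $B$ is not malleable. The shifts with bases $B\oplus\Cb$ and $B\oplus B$ are nevertheless s-malleable by Theorem~\ref{T-bernoulli}.
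\end{remark}

\section{Malleability of Markov random fields}\label{S-markov}

In this section we construct frames for measures which are not products. Suppose that $G$ is finitely generated, and fix a locally finite Cayley graph on which $G$ acts by left translation. Let $\Sigma$ be a finite set with at least two elements, two of which we label $0$ and $1$.

By a \emph{positive Markov random field} we mean a shift-invariant measure $\mu$ on $\Sigma^G$ which is a Gibbs measure for a real-valued shift-invariant interaction supported on the cliques of the graph (see \cite{GeoHagMae01}). We regard $\Pb=\mu\times\mu$ as a measure on $\Omega=\Sigma^S$ and write $\omega=(x,y)$. Then $\Pb$ is a Gibbs measure for the sum of the energies of the two rows. We will use the following consequences of this.
\begin{enumerate}
\item[(a)] The conditional probability of a pattern above $n$ sites, given everything else, is bounded below by a positive constant depending only on $n$. In particular, changes of finitely many coordinates preserve null sets.
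\item[(b)] The measure $\Pb$ is preserved by the equivalence relation under which two configurations are related if they differ in finitely many coordinates and their energy difference is zero.
\end{enumerate}

The \emph{disagreement clusters} of $(x,y)$ are the connected components of $\{g:x_g\neq y_g\}$. A clique meets at most one of them. So if we exchange $x$ and $y$ on a finite cluster, then on each clique their two restrictions are either unchanged or exchanged, and the energy difference is zero. This observation, and its use in the next lemma, go back to van den Berg \cite{Ber93}.

\begin{lemma}\label{L-mixing}
If almost surely all disagreement clusters are finite, then the action $G\curvearrowright(\Sigma^G,\mu)$ is mixing.
\end{lemma}

\begin{proof}
Let $w_1$ and $w_2$ be functions on $\Sigma^G$, bounded by one, which depend on finite sets $F_1$ and $F_2$ of coordinates. Exchanging $x$ and $y$ on the clusters which meet $F_1$ is an involution, and it preserves $\Pb$ by (b). It turns $w_1(x)w_2(x)$ into $w_1(y)w_2(x)$ unless some cluster meets both $F_1$ and $F_2$. So the covariance of $w_1$ and $w_2$ is bounded by twice the probability of this event, which tends to zero as $F_2$ is translated to infinity.
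\end{proof}

\begin{lemma}\label{L-markov frame}
If almost surely all disagreement clusters are finite, then $\Pb$ admits a frame.
\end{lemma}

\begin{proof}
By Lemma~\ref{L-mixing} the measure $\Pb$ is ergodic. So an equivariant random subset of $G$ which is nonempty with positive probability is almost surely nonempty, and hence almost surely infinite.

Let $D(\omega)$ be the union of the disagreement clusters having at least two points. We first check that $G$ acts essentially freely on the values of $D$. Given $g\neq1$, choose infinitely many pairwise disjoint triples $\{h,h',gh\}$ in which $h'\neq gh$ is a neighbour of $h$. By (a), there is almost surely one of them for which $x$ and $y$ disagree at $h$ and $h'$ and agree at $gh$. Then $h\in D$ and $gh\notin D$, so that $gD\neq D$.

Let $L_0$ be the set of sites which neither lie in $D$ nor have a neighbour in $D$. By (a) it is nonempty with positive probability, and so it is almost surely infinite. Every locally finite Borel graph has a Borel maximal independent set \cite[Section 4]{KecSolTod99}. As in the proof of Lemma~\ref{L-selection}, we can therefore choose, equivariantly in $D$, a maximal set $L\subseteq L_0$ of pairwise nonadjacent sites. It is infinite, and by Lemma~\ref{L-selection} we can partition it into ordered quadruples, again equivariantly in $D$.

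The pieces will be the components of $D$, these quadruples, and the remaining singletons. A quadruple of the partition will be a clock if it is active and $x_h=y_h=0$ for every neighbour $h$ of each of its four points. We let $\xi(\omega)$ record $D(\omega)$ and the set of clocks.

Any quadruple of the partition can be turned into a clock by modifying $\omega$ above its four points and their neighbours. None of these sites lies in $D$, and the modification only removes or creates one-point clusters. It therefore leaves $D$, and hence the partition, unchanged. By (a) the set of configurations having a clock cannot be null, and so there are almost surely infinitely many clocks.

Exchanging the rows above a piece preserves the disagreement set, the set of sites at which $x$ and $y$ are both $0$, and the set of active quadruples of the partition. It thus preserves $\xi$. The disagreement sites in a piece form a union of clusters, and so this move has energy difference zero.

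Applying $b$ at a clock affects only sites of that clock. These have no disagreeing neighbours and no neighbours in $L$, and so $\xi$ is again preserved. In the row $y$, the move changes a $1$ to a $0$ at one site and a $0$ to a $1$ at another, while all neighbours of both sites carry $0$. The two energy differences cancel by the shift invariance of the interaction. Condition (3) of Definition~\ref{D-frame} now follows from (b).
\end{proof}

\begin{theorem}\label{T-markov}
Let $\mu$ be a positive Markov random field on an infinite finitely generated group $G$. Suppose that the disagreement clusters of two independent samples are almost surely all finite. Then $G\curvearrowright(\Sigma^G,\mu)$ is mixing and s-malleable.
\end{theorem}

\begin{proof}
Mixing is Lemma~\ref{L-mixing}. For a controlled permutation $\pi$, define $\Theta_\pi(w)=w\circ T_\pi$ on $L^\infty(\Omega,\Pb)$. This is a measure-preserving automorphism which satisfies \eqref{E-lift} for every function $a$ on $\Sigma$, as well as the other conclusions of Lemma~\ref{L-lift}. The proof of Theorem~\ref{T-bernoulli} uses nothing more than these properties and a frame, which is supplied by Lemma~\ref{L-markov frame}.
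\end{proof}

The main theorem of \cite{Pop07} concerns a group $G$ having an infinite normal subgroup $H$ with the relative property (T), and an s-malleable action of $G$ which is weakly mixing on $H$. It states that every measurable cocycle with values in a closed subgroup of the unitary group of a finite von Neumann algebra is cohomologous to a homomorphism. We thus obtain the following.

\begin{corollary}\label{C-superrigid}
Let $G$ and $\mu$ be as in Theorem~\ref{T-markov}, and suppose that $G$ has an infinite normal subgroup with the relative property (T). Then every measurable cocycle for $G\curvearrowright(\Sigma^G,\mu)$ with values in a closed subgroup of the unitary group of a finite von Neumann algebra is cohomologous to a homomorphism. This includes all countable and all compact metrizable target groups.
\end{corollary}

\begin{remark}\label{R-potts}
The hypothesis of Theorem~\ref{T-markov} can hold in the presence of a phase transition, by the usual Peierls argument. Suppose that $G$ is nonamenable, and let $d$ be the degree and $c>0$ the edge isoperimetric constant of the Cayley graph. Let $\mu$ be the state of the ferromagnetic $m$-state Potts model at inverse temperature $J$ which is obtained from the boundary condition $0$ (see \cite{GeoHagMae01}). Set $\delta=(m-1)e^{-Jc}$.

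In finite volume, a given set $C$ is a union of components of $\{g:x_g\neq0\}$ with probability at most $\delta^{|C|}$, as one sees by resetting the spins in $C$ to $0$. For a finite set $A$, there are at most $2^{dn}$ sets $C\supseteq A$ of size $n$ all of whose components meet $A$. So if $2^d\delta\leq1/2$, the probability that $x$ is nowhere zero on $A$ is at most $2(2^d\delta)^{|A|}$, and this bound passes to $\mu$.

At every disagreement site one of $x$ and $y$ is nonzero. Hence the expected number of self-avoiding paths of $n$ disagreement sites starting at the identity is at most $4(d\,2^{d+1}\delta)^n$. For large $J$ this tends to zero, and all disagreement clusters are finite.
\end{remark}

\section{Malleability of generalized Bernoulli shifts}\label{S-generalized}

Let $G$ act on a nonempty countable set $I$, and let $(X_0,\mu_0)$ be a probability space such that $\mu_0$ is not a point mass. In this final section $\sigma$ denotes the action $G\curvearrowright(X_0,\mu_0)^I$ and $M=L^\infty(X_0^I)$. For $i\in I$ we write $G_i$ for the stabilizer of $i$ and $I_i$ for the union of the finite $G_i$-orbits in $I$.

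An equivariantly chosen exchange time at the site $i$ must be $G_i$-invariant, and so it can depend only on the coordinates in $I_i$. The size of this set turns out to decide malleability.

\begin{lemma}\label{L-path}
If $I_i$ is infinite for every $i\in I$, then there is a continuous path in $\cC(\sigma)$ from the identity to the flip.
\end{lemma}

\begin{proof}
Choose $E\subseteq X_0$ with $0<\mu_0(E)<1$, and for $x,y\in X_0^I$ set
\[
D(x,y)=\{j\in I:x_j\in E\text{ and }y_j\in E\}.
\]
Points belong to $D$ independently with probability $p=\mu_0(E)^2$.

Fix a representative $i$ of a $G$-orbit, and list the finite $G_i$-orbits as $O_1,O_2,\ldots$. The random variables $|D\cap O_n|$ are independent and $G_i$-invariant, and none of them takes any value with probability greater than $\max(p,1-p)$. Their joint distribution is therefore atomless. So there is a $G_i$-invariant function $u_i(D)$ which is uniformly distributed on $[0,1]$. Setting $u_{gi}(D)=u_i(g^{-1}D)$, and doing this for each orbit, we get uniformly distributed functions $u_j$ with $u_{gj}(gD)=u_j(D)$ for all $j\in I$ and $g\in G$.

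For $t\in[0,1]$ let $T_t$ exchange $x_j$ and $y_j$ at every $j$ with $u_j(D(x,y))<t$. This does not change $D$, and so $T_t$ is an equivariant involution. Conditionally on $D$, the pairs $(x_j,y_j)$ are independent and have flip-invariant distributions, whence $T_t$ preserves the measure. The images of a point under $T_s$ and $T_t$ differ at a given site with probability at most $|s-t|$, so that the path is continuous. Finally, $T_0$ is the identity and $T_1$ is the flip.
\end{proof}

\begin{lemma}\label{L-one atom}
If $\mu_0$ has at most one atom, then the flip lies on a continuous one-parameter subgroup of $\cC(\sigma)$.
\end{lemma}

\begin{proof}
Remove from $X_0\times X_0$ the point $(a,a)$ if there is an atom $a$. What remains is atomless and meets the diagonal in a null set. So the flip is an essentially free involution of it, and is thus conjugate to the half turn of a circle. Transfer the rotation flow of the circle, extend it by fixing $(a,a)$, and apply it at every site.
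\end{proof}

The obstructions come from the fixed point algebras of stabilizers, which play a similar role in \cite{PopVae08}.

\begin{lemma}\label{L-obstruction}
Suppose that $I_i$ is finite for some $i\in I$. If $\mu_0$ has at least two atoms then $\sigma$ is not malleable, and if $\mu_0$ has exactly one atom then $\sigma$ is not s-malleable.
\end{lemma}

\begin{proof}
Let $H$ be the pointwise stabilizer of $I_i$. It has finite index in $G_i$, and so all of its orbits outside $I_i$ are infinite. A generalized Bernoulli shift all of whose index orbits are infinite is weakly mixing \cite[Proposition 2.3]{PopVae08}. Thus, with $Z=X_0^{I_i}$ and $A=L^\infty(Z)$, the algebras of $H$-invariant elements in $M$ and $M\ovt M$ are $A$ and $A\ovt A$. Restriction therefore defines a continuous homomorphism from $\cC(\sigma)$ to the automorphism group of $A\ovt A$. An element of $\cC(\sigma)$ which maps $M\otimes1$ onto $1\otimes M$ maps $A\otimes1$ onto $1\otimes A$.

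Suppose that $\mu_0$ has at least two atoms, so that $A$ has distinct minimal projections $e_1$ and $e_2$. The stabilizer of a minimal projection of $A\ovt A$ is an open subgroup of $\cC(\sigma)$. So every $\alpha$ in the identity component fixes $e_1\otimes e_2$ and $e_2\otimes e_2$. Then $\alpha(e_1\otimes1)$ dominates the first of these projections and is orthogonal to the second, which is impossible for a projection in $1\otimes A$. Hence $\sigma$ is not malleable.

Now suppose that $\mu_0$ has exactly one atom. Then $Z$ has exactly one atom $z_0$, whose mass $\lambda$ lies in $(0,1)$. Assume that $(\alpha_t)$ and $\beta$ witness s-malleability, and set
\[
\gamma=\alpha_1\beta=\alpha_{1/2}\,\beta\,\alpha_{1/2}^{-1}.
\]
The transformations of $Z\times Z$ induced by $\beta$ and $\gamma$ are conjugate, and so their fixed point sets have the same measure.

Since $\beta$ fixes $A\otimes1$ pointwise, its transformation has the form $(z,w)\mapsto(z,\beta_z(w))$, where almost every $\beta_z$ is a measure-preserving automorphism of $Z$. Each such $\beta_z$ fixes $z_0$, and so the fixed point set has measure at least $\lambda$.

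On the other hand $\gamma(A\otimes1)=1\otimes A$. So under the transformation induced by $\gamma$, the first coordinate of the image of $(z,w)$ is $\theta(w)$ for some measure-preserving automorphism $\theta$ of $Z$. The fixed point set is then contained in $\{(z,w):z=\theta(w)\}$, which has measure $\lambda^2<\lambda$. This is a contradiction.
\end{proof}

Combining Lemmas~\ref{L-path}, \ref{L-one atom}, and \ref{L-obstruction} with Popa's deformation for atomless bases, which was recalled in Section~\ref{S-intro} and works for any index set, we obtain the classification.

\begin{theorem}\label{T-generalized}
For the action $\sigma\colon G\curvearrowright(X_0,\mu_0)^I$, the following are equivalent:
\begin{enumerate}
\item $\sigma$ is malleable;
\item there is a continuous path in $\cC(\sigma)$ from the identity to the flip;
\item either $\mu_0$ has at most one atom, or $G_i$ has infinitely many finite orbits in $I$ for every $i\in I$.
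\end{enumerate}
If some $G_i$ has only finitely many finite orbits, then $\sigma$ is s-malleable if and only if $\mu_0$ has no atoms.
\end{theorem}

\begin{corollary}\label{C-separate}
The group $\mathrm{SL}_3(\Zb)$ has an essentially free weakly mixing probability-measure-preserving action $\sigma$ which is not s-malleable, although the flip lies on a continuous one-parameter subgroup of $\cC(\sigma)$.
\end{corollary}

\begin{proof}
Let $I$ be the set of lines in $\Qb^3$, and let $\mu_0$ be the average of a point mass and Lebesgue measure on $[0,1]$. The action on $I$ is transitive and every nontrivial element moves infinitely many lines, so that $\sigma$ is weakly mixing and essentially free. The stabilizer of the first coordinate axis contains the maps
\[
(v_1,v_2,v_3)\mapsto(v_1+mv_2+nv_3,\,v_2,\,v_3),\qquad m,n\in\Zb,
\]
under which every other line has infinite orbit. Now apply Lemmas~\ref{L-one atom} and~\ref{L-obstruction}.
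\end{proof}

If every stabilizer has infinite index in its normalizer, then $\sigma$ is s-malleable for every base. Indeed, an orbit $G/H$ is partitioned by the translates of $N_G(H)/H$, and on each translate we can apply Theorem~\ref{T-bernoulli} for the group $N_G(H)/H$. By equivariance, the result does not depend on which element of $G$ is used to make the translation. We have not determined what happens between this situation and that of Lemma~\ref{L-obstruction}.

\begin{problem}
Suppose that $I_i$ is infinite for every $i\in I$. For which bases is the action $G\curvearrowright(X_0,\mu_0)^I$ s-malleable?
\end{problem}

\end{document}
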